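# Blow-up below the scaling exponent for the Schrödinger equation with white noise dispersion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belaouar, de Bouard and Debussche conjectured that a Brownian modulation of the dispersion prevents blow-up for the one-dimensional Schrödinger equation with nonlinearity $|u|^{2\sigma}u$ whenever $\sigma<4$. Global existence was known for $\sigma\le2$. We disprove the conjecture: for $\sigma<4$ close to $4$, there are smooth data of any mass that blow up with probability arbitrarily close to one. We also prove that for $2<\sigma\le3$ every $H^1$ solution is almost surely global.

## 1. Introduction

Chouk and Gubinelli [6] and Chouk, Gubinelli, Li, Li and Oh [7] asked how much an irregular modulation of the dispersion regularizes a dispersive equation. The paper [7] shows that it can restore well-posedness for very rough data. We study the other form of the question, namely whether it prevents singularities. The standard model is

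$$du=\tfrac i2\,\partial_x^2u\circ dB_t+if(u)\,dt,\qquad f(u)=\kappa|u|^{2\sigma}u,\qquad x\in\mathbb R,\tag{1.1}$$

where $B$ is a Brownian motion. The value of $\kappa\ne0$ is immaterial, by scaling and conjugation. We fix a convenient $\kappa>0$ in Section 3.

Put $p=-i\partial_x$ and $S(b)=e^{-ibp^2/2}$. Equation (1.1) means that $v=S(-B_t)u$ solves

$$\dot v=\mathcal X_{B_t}(v),\qquad \mathcal X_b=iF_b,\qquad F_b(v)=S(-b)f(S(b)v).\tag{1.2}$$

For $\sigma\ge2$ this is a locally Lipschitz equation in $H^1$. It conserves $\|u\|_2$, and the solution continues as long as $\|u\|_\infty$ is bounded. Let $T^*$ be its lifespan.

**Previous results.** The unmodulated focusing equation has blow-up for $\sigma\ge2$. For (1.1), global existence was proved by de Bouard and Debussche [9] for $\sigma<2$ and by Debussche and Tsutsumi [10] for $\sigma=2$. Pathwise versions are in [6, 11, 18].

The scaling of (1.1) preserves the mass when $\sigma=4$. Belaouar, de Bouard and Debussche [2] conjectured global existence for all $\sigma<4$, with numerical support in [2, 8, 13]; see also [18, 19]. A proof was announced in an early preprint version of [11], but the published paper does not go beyond the mass-critical case. Robert [18] showed that the range of linear Strichartz estimates does not improve.

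**Theorem 1 (the conjecture is false).** *There is $\sigma_0<4$ such that for each $\sigma\in(\sigma_0,4]$ there is an even function $g\in H^1\cap L^1$ with the following property. Let $\zeta,\lambda>0$ and $\epsilon=\zeta^{2\sigma}\lambda^{-4}$, and let*

$$u_0(x)=\zeta\,(g+h)(\lambda x),\qquad h\text{ even},\quad\|h\|_{H^1}\le\epsilon^3 .$$

*Then $\mathbb P(T^*\le\lambda^{-4}\epsilon^{-5})\to1$ as $\epsilon\to0$, uniformly in $\zeta,\lambda,h$.*

For $\sigma<4$, fix the mass and let $\lambda\to\infty$. This gives $C_c^\infty$ data of any prescribed mass that blow up in arbitrarily short time, with probability arbitrarily close to one.

**Theorem 2 (the noise prevents supercritical blow-up).** *If $2\le\sigma\le3$ and $u_0\in H^1(\mathbb R)$, then $T^*=\infty$ almost surely.*

The exponent at which blow-up begins therefore lies in $[3,4)$. We do not determine it.

Taking $\lambda=1$ in Theorem 1 gives blow-up, after a long time, for arbitrarily small data. This conflicts with the small-data decay result stated for $\sigma>3$ in [12], if that result is read (as in [19]) as including almost sure global existence.

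**The mechanism.** For a concentrated solution the Brownian motion is fast. In the clock given by its local time, (1.2) averages to $\partial_sv=i\int F_b(v)\,db$. This equation has solitons, which are Gaussian when $\sigma=4$. Fluctuations of the local time make a soliton radiate, and change its mass $m$ and inverse width $\lambda$. We show that $\log\lambda$ drifts up more than ten times faster than $\log m$ drifts down. This forces collapse, provided the radiation never destroys the soliton. Most of the proof controls the radiation.

The averaged equation is of dispersion-managed type; see [5] for its ground states and [4] for the role of Gaussians. We borrow the corrector method [14], soliton modulation theory [3], the Wiener-lemma approach to dispersive estimates [1], and the interaction identity of [15]. Standard facts on local times are in [17].

## 2. Proof of Theorem 2

Let $M=\|v\|_2^2$, $K=\|pv\|_2^2$ and $V_b(v)=\frac{\kappa}{2\sigma+2}\int|S(b)v|^{2\sigma+2}$. We let vector fields act on functionals by differentiation. Since $DV_b[h]=\operatorname{Re}\langle F_b,h\rangle$,

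$$\mathcal X_bK=4\,\partial_bV_b.\tag{2.1}$$

Constants in this section depend only on $M,\kappa,\sigma$. The $L^4L^\infty$ Strichartz estimate and $\|S(c)v\|_\infty\lesssim K^{1/4}$ give $\int(V_c+\|F_c\|_2)\,dc\lesssim K^{(\sigma-2)/2}$. Hence, for a large constant $C_0$,

$$E(b,v)=C_0+K-4\int\operatorname{sgn}(b-c)V_c(v)\,dc\simeq1+K .$$

Apply Itô's formula to $E_t=E(B_t,v_t)$. The term $\frac12\partial_b^2E$ cancels (2.1). The remaining drift is

$$-4\int\operatorname{sgn}(B_t-c)\operatorname{Re}\langle F_c,iF_{B_t}\rangle\,dc=O\big(K^{(\sigma-2)/2}\|u\|_\infty^{2\sigma}\big).$$

Let $\tau_\Lambda=\inf\{t:K\ge\Lambda^2\}$ and $\tau=T\wedge\tau_\Lambda$. As $\sigma\le3$ and the square root is concave,

$$\mathbb E\sqrt{E_\tau}\lesssim\sqrt{E_0}+T+\mathbb E\int_0^\tau\|u\|_\infty^6\,dt.\tag{2.2}$$

Next let $a(x)=\ell(1-e^{-|x|/\ell})$ and $I(b,v)=\iint a(x-y)|u(x)|^2|u(y)|^2$, where $u=S(b)v$. The nonlinearity preserves $|u|$, so $\mathcal X_bI(b,\cdot)=0$. Since $a''=2\delta_0-\ell^{-1}e^{-|x|/\ell}$, the identity of [15] gives

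$$\partial_b^2I=\iint a''(x-y)\,|u'(x)\bar u(y)+u(x)\bar u'(y)|^2\ge2\big\|\partial_x|u|^2\big\|_2^2-4MK/\ell .$$

Also $0\le I\le\ell M^2$ and $\|u\|_\infty^6\lesssim\|\partial_x|u|^2\|_2^2$. Itô's formula with $\ell=\sqrt T\Lambda$ therefore yields $\mathbb E\int_0^\tau\|u\|_\infty^6\lesssim\sqrt T\Lambda$.

Insert this in (2.2), divide by $\Lambda$, and let $\Lambda\to\infty$. We get $\mathbb P(T^*<T)\le C\sqrt T$ for all data of mass $M$. By the strong Markov property,

$$\mathbb P(\tau_\Lambda<\infty,\ T^*<\tau_\Lambda+T)\le C\sqrt T .$$

On $\{T^*<\infty\}$ this event holds for all large $\Lambda$. Thus $\mathbb P(T^*<\infty)\le C\sqrt T$ for every $T>0$. ∎

## 3. The soliton of the averaged equation

From now on all functions of $x$ are even. We fix a small absolute constant $\delta$ and put $\eta=\delta^2$. We then take $\sigma$ close to $4$, and finally $\epsilon$ small; $o(1)$ refers to these last two choices. Implicit constants may depend on $\delta$. Constants $C$ in exponents are absolute.

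Write $z=(b,x)$ and $v^\sharp(z)=S(b)v(x)$. Let $\Sigma^k=H^k\cap\langle x\rangle^{-k}L^2$. Let $\phi_n$ be the normalized Hermite function of degree $2n$ with $\phi_n(0)>0$, and set $\mathsf N\phi_n=2n\phi_n$. Let $P^\perp$ project onto $\operatorname{span}(\phi_0,\phi_1)$, and put $P=1-P^\perp$.

With $\theta=\arctan b$, the lens transform gives

$$|v^\sharp(z)|=\langle b\rangle^{-1/2}\big|(e^{-i\theta\mathsf N}v)(x/\langle b\rangle)\big|,\qquad F_b(v)=\langle b\rangle^{-\sigma}e^{i\theta\mathsf N}f(e^{-i\theta\mathsf N}v).\tag{3.1}$$

In particular $|v^\sharp(z)|\lesssim\langle z\rangle^{-1/2}\|v\|_{\Sigma^1}$. Put $Q=\int V_b\,db$ and $\bar F=\int F_b\,db=\nabla Q$. Since $f\in C^8$, the map $\bar F$ is $C^1$ on $\Sigma^7$, continuously in $\sigma$.

**The case $\sigma=4$.** Let $\operatorname{av}$ denote the average over $\varphi\in[0,\pi]$. Put $\mathsf s=\frac15+\frac45\cos\varphi$ and $e_n=2^{-n}\binom{2n}n^{1/2}$. The Hermite generating function gives

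$$w_{mn}:=\sqrt5\,\langle\phi_m,e^{-4x^2}\phi_n\rangle=\frac{\sqrt{(2m)!(2n)!}}{(m+n)!}\operatorname{av}\big[\mathsf s^{m+n}\cos(m-n)\varphi\big].\tag{3.2}$$

Choose $\kappa$ so that $f(\phi_0)=c_0\sqrt5\,e^{-4x^2}\phi_0$, with $c_0=5/(2\pi)$. Then

$$F_b(\phi_0)=\sum_nf_n(b)\phi_n,\qquad f_n(b)=c_n\frac{(1+ib)^{n-2}}{(1-ib)^{n+2}},\qquad c_n=c_0e_n(4/5)^n.\tag{3.3}$$

Since $\langle b\rangle^{-4}db=\cos^2\theta\,d\theta$, we obtain

$$\bar F(\phi_0)=(\tfrac12p^2+1)\phi_0,\qquad \bar F'(\phi_0)\rho=W\rho+W_2\bar\rho,\qquad W_2P=0.$$

The matrix $W$ is symmetric and tridiagonal, with $W_{nn}=\frac{25}4w_{nn}$ and $W_{n,n+1}=\frac{25}8w_{n,n+1}$. It is nonnegative, because $\langle\rho,W\rho\rangle=5\kappa\iint|\phi_0^\sharp|^8|\rho^\sharp|^2$. Define

$$H_*=P(\tfrac12p^2-W)P=:\tfrac12p^2+\mathcal V_* .$$

**Lemma 3.** *We have $H_*\ge0$. Suppose $\psi=P\psi$ solves $\frac85H_*\psi=E\psi$. If $E>0$ and $\psi\in H^1$, or if $E=0$ and $\psi'\in L^2$, then $\psi=0$.*

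*Proof.* Write $\psi=\sum_{n\ge2}(-1)^ny_n\phi_n$ and $y_n=e_nu_n$. Then $\|\psi'\|_2^2=\sum(n+\frac12)e_n^2|u_{n+1}-u_n|^2$. From (3.2) and $\operatorname{av}[\mathsf s^m\cos\varphi]=\frac45m\operatorname{av}[\mathsf s^{m-1}\sin^2\varphi]$, we get

$$\tfrac85\langle\psi,H_*\psi\rangle=\sum_{n\ge2}\alpha_ne_n^2|u_{n+1}-u_n|^2-\sum_{n\ge2}\mathsf v_n|y_n|^2,\tag{3.4}$$

where

$$\alpha_n=(2n+1)\big(\tfrac25-4\operatorname{av}[\mathsf s^{2n}\sin^2\varphi]\big),\qquad \mathsf v_n=\tfrac54\operatorname{av}\big[\mathsf s^{2n-2}(1-\mathsf s^2)(5\mathsf s^2-\mathsf s-3)\big].$$

The values $\alpha_1=0$, $\alpha_2=1.088$ and $\mathsf v_2=-0.192$ are exact. The ratio $\alpha_n/(2n+1)$ increases, so it is at least $0.2176$ for $n\ge2$.

Let $\mathcal Q$ be the first sum in (3.4) plus $0.192|y_2|^2$. By Cauchy–Schwarz, $|y_n|^2\le r_n\mathcal Q$, where

$$r_2=1/0.192,\qquad r_{n+1}=\tfrac{2n+1}{2n+2}(r_n+\alpha_n^{-1}).$$

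By induction $r_n\le1/0.192$. With $\cos\varphi_0=(\sqrt{61}-1)/8$,

$$\sum_{n\ge3}\mathsf v_n^+\le\tfrac54\operatorname{av}(5\mathsf s^2-\mathsf s-3)_+=\tfrac1\pi\big(\sin2\varphi_0+\sin\varphi_0-\tfrac74\varphi_0\big)<0.15 .$$

So (3.4) is at least $\mathcal Q/5$, and $H_*\ge0$.

If $E=0$, sum the equation against $\bar y_n$ up to $N$. Since $y_n$ is bounded, the boundary term is $O\big((N\alpha_Ne_N^2|u_{N+1}-u_N|^2)^{1/2}\big)$. This tends to zero along a subsequence, so $\mathcal Q=0$.

If $E>0$, take $y$ real. The sequence $b_n=\alpha_ne_n/e_{n+1}=\frac45n+O(1)$ increases. With $J_n=b_n(y_{n+1}-y_n)$, the equation reads $J_n-J_{n-1}=(U_n-E)y_n$, where $U_n=O(1/n)$. For large $n$, the quantity $I_n=J_n^2+Eb_ny_ny_{n+1}$ is comparable to $J_n^2+ny_n^2$, and

$$I_n-I_{n-1}=E(b_n-b_{n-1})y_n^2+U_ny_n(J_n+J_{n-1})\ge-Cn^{-3/2}(I_n+I_{n-1}).$$

So $\liminf I_n>0$ unless $\psi=0$. But $\psi\in H^1$ implies $\sum I_n/n<\infty$. ∎

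**The case of $\sigma$ near $4$.** We solve

$$g=(\tfrac12p^2+\omega)^{-1}\bar F(g),\qquad P^\perp g=\phi_0,$$

for real $g\in\Sigma^7$, $\omega$ and $\kappa$. At $\sigma=4$ the linearization is Fredholm of index zero, since $W$ is tridiagonal with entries tending to zero. It is injective: a kernel element satisfies $(H_*+1)\dot g=0$, so $\dot g=0$, and then $\dot\kappa=\dot\omega=0$. The implicit function theorem gives a solution with $(g,\omega)\to(\phi_0,1)$ as $\sigma\to4$. This defines $g$ and $\kappa$.

For $\varpi=(\zeta,a,\lambda)\in\mathbb C^*\times\mathbb R\times\mathbb R_+$, put

$$\mathcal T_\varpi=\zeta S(-a)D_\lambda,\qquad D_\lambda v=v(\lambda\,\cdot).$$

The curve $g_s=e^{i\omega s}S(-s)g$ solves $\partial_sv=i\bar F(v)$. The linearization in the moving frame is

$$\mathcal L=-i(\tfrac12p^2+\omega)+i\bar F'(g).$$

It preserves the tangent space $\mathsf T=\operatorname{span}_{\mathbb R}(g,ig,xg',ig'')$ of the family $\mathcal T_\varpi g$. Let $\Pi$ be the projection onto the range of $P$ along $\mathsf T$. At $\sigma=4$ we have $\Pi=P$.

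## 4. Linear estimates

Put $\gamma=\frac32-\eta$ and $\gamma'=\frac32-2\eta$. We use three spaces.

- $Z$ consists of the $\psi$ for which $\psi^\sharp$ is bounded and continuous, with $\|\psi\|_Z=\sup|\psi^\sharp|$.
- $Y$ is the completion of the Schwartz functions under $\big\|\sup_x\langle z\rangle^{-\gamma}|\psi^\sharp|\big\|_{L^2_b\cap L^\infty_b}$.
- $X$ consists of the functions $h=\mathcal E\Theta:=\int S(-b)\Theta(b,\cdot)\,db$. Its norm is the infimum over $\Theta$ of $\big\|\int\langle z\rangle^\gamma|\Theta|\,dx\big\|_{L^2_b\cap L^4_b}$.

The dispersive estimate and Hölder's inequality give

$$|h^\sharp(z)|\lesssim\langle b\rangle^{-1/2}\|h\|_X,\qquad|\langle\psi,h\rangle|\le\|\psi\|_Y\|h\|_X,\tag{4.1}$$

$$\|\mathcal E\Theta\|_X\lesssim\sup\langle z\rangle^{3-\eta/2}|\Theta|,\qquad\|\mathcal E(U\psi^\sharp)\|_X\lesssim\|\psi\|_Y\sup\langle z\rangle^{4-\eta/2}|U|.\tag{4.2}$$

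We have $\Sigma^3\subset X\subset L^2\cap Z$ and $H^1\subset Z\subset Y$. For the last inclusion, note that mollifying and truncating $\psi$ averages $\psi^\sharp$ over translations and Galilean boosts. The inclusion $X\subset Y$ is compact, by Arzelà–Ascoli. Fourier transforms of elements of $X$ are locally $C^{3/4}$. A change of variables gives

$$\|D_{1/L}h\|_X\lesssim L^{2\gamma}\|h\|_X,\qquad\|D_{1/L}\psi\|_Y\lesssim\|\psi\|_Y\qquad(L\ge1),\tag{4.3}$$

and bounds $L^{-C}$ for $L<1$.

The group $S(t)$ is strongly continuous on $X$ and $Y$. If $\mathcal V:Y\to X$ is bounded, the Dyson series defines $e^{-it(p^2/2+\mathcal V)}$. For bounded $t$ it differs from $S(t)$ by $O(|t|)$ as a map $Y\to X$.

Let $\mathfrak A$ be the algebra of bounded operators $T:Y\to X$ for which $\lambda\mapsto D_\lambda TD_\lambda^{-1}$ is Lipschitz on $[\frac12,2]$. It contains the rank-one operators built from $\Sigma^5$. By (4.2) and $(2b\partial_b+x\partial_x)g^\sharp=(xg')^\sharp$, it also contains both components of $\bar F'(g)$, and these depend continuously on $\sigma$. Hence $\mathcal V_*\in\mathfrak A$, and for $\rho=P\rho$,

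$$i\Pi\mathcal L\rho=(H_*+\omega+T_1)\rho+T_2\bar\rho,\qquad T_j=PT_jP=o(1)\text{ in }\mathfrak A.\tag{4.4}$$

**Lemma 4.** *The operator $H_0=H_*-iP^\perp$ satisfies $\|e^{-itH_0}\|_{X\to Y}\lesssim\langle t\rangle^{-\gamma'}$ for $t\ge0$.*

*Proof.* Say that a function of $t\ge0$ *decays* if its norm is $O(\langle t\rangle^{-\gamma'})$. Convolutions are in time, and hats denote Laplace transforms in the variable $\mu$.

*Step 1: the slow part of the free flow.* Let $k(t,x)=(2\pi it)^{-1/2}e^{ix^2/2t}$, $k_+=1_{t>0}k$ and $\chi=1_{t>0}te^{-t}$. Put $\mathsf d=2i\chi'*k_+(\cdot,0)$, which is $O(\langle t\rangle^{-3/2})$. From $\hat k_+=(2i\mu)^{-1/2}e^{i|x|\sqrt{2i\mu}}$ and $\hat{\mathsf d}=\sqrt{2i\mu}\,\hat\chi$, we get

$$\begin{gathered}k_+(\cdot,x)*\mathsf d*k_+(\cdot,y)=\chi*k_+(\cdot,|x|+|y|),\\ \mathsf d*k_+(\cdot,x)=\chi*(|x|t^{-1}k_+)=O(\langle x\rangle t^{-3/2}).\end{gathered}\tag{4.5}$$

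The last bound uses that $|x|t^{-1}k_+$ has a uniformly bounded primitive. Define

$$\mathsf a=\mathsf d*S(\cdot)\delta_0,\qquad\ell(t)h=(S(t)h)(0),\qquad\mathsf G=S-\mathsf a*\ell .$$

We claim that $\mathsf a$, $\mathsf d*\ell$ and $\mathsf G$ decay in $Y$, in $X^*$, and as maps $X\to Y$, respectively.

We have $|\mathsf a(t)^\sharp|\lesssim\langle t+b\rangle^{-1/2}$. On $|z|\ge t/10$, such a bound contributes $O(\langle t\rangle^{-\gamma'})$ to the $Y$ norm. The difference $1_{t>0}k(t+b,x)-k_+(t+b,x)$ is supported in $|t|\le|b|$ and has $L^1_t$ norm $O(|b|^{1/2})$. So (4.5) gives $|\mathsf a(t)^\sharp|\lesssim\langle z\rangle t^{-3/2}$ on $|z|\le t/10$. Thus $\mathsf a$ decays. So does $\mathsf d*\ell$, whose kernel at the source point $z'=(b',y)$ is $\mathsf a(t)^\sharp(-b',y)$.

For $\mathsf G$, sources supported in $|z'|\ge t/10$ have $Z$ norm $O(\langle t\rangle^{-\gamma'})$, which suffices because $\mathsf a$ is integrable. The bound $|(\mathsf G(t)h)^\sharp|\lesssim\langle t+b\rangle^{-1/2}\|h\|_X$ handles $|z|\ge t/10$. In the remaining region, put $T=t+b-b'$. The kernel of $S(t)$ is $\frac12[k(T,x-y)+k(T,x+y)]$. Both it and, by (4.5), the kernel of $\mathsf a*\ell$ equal

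$$k(T,|x|+|y|)+O(\langle z\rangle\langle z'\rangle t^{-3/2}).$$

This proves the claim.

*Step 2: invertibility.* Write $H_0=\frac12p^2+\mathcal V_0$ and $\mathsf m=1-\hat\chi+\sqrt\mu\,\hat\chi$. In $\operatorname{Re}\mu\ge0$, the function $\mathsf m$ vanishes only at $0$. The transform of $e^{-itH_0}h$ is $\psi=\hat{\mathsf G}q+\hat{\mathsf a}c$, where $(q,c)\in X\oplus\mathbb C$ solves

$$q+i\mathcal V_0(\hat{\mathsf G}q+\hat{\mathsf a}c)=h,\qquad\mathsf mc-\mathsf m\hat\ell q=0 .$$

Here $\mathsf m\hat\ell$ is the transform of $(\mathsf G\,\cdot)(0)+(2i)^{-1/2}\mathsf d*\ell$. So the operator of this system is $1+\hat{\mathcal K}$, where $\mathcal K$ is compact-valued, continuous and decaying.

Let $(q,c)$ be in its kernel, with $\operatorname{Re}\mu\ge0$. Then $(\mu+\frac i2p^2)\psi=q=-i\mathcal V_0\psi$. Testing against $\phi_0,\phi_1$ gives $P^\perp\psi=0$, so $H_*\psi=i\mu\psi$. There are three cases.

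- If $i\mu\notin[0,\infty)$, then $\psi\in H^2$. So $\psi=0$, because $H_*\ge0$.
- If $i\mu=E>0$, the symmetry of $\mathcal V_*$ gives $\operatorname{Re}\langle q,\psi\rangle=0$. Since $\psi$ is the boundary value of $\hat Sq$, the Fourier transform of $q$ vanishes at $\pm\sqrt{2E}$. It is $C^{3/4}$, so $\psi\in H^2$.
- If $\mu=0$, the second equation says that the Fourier transform of $q$ vanishes at $0$. Since $\psi'$ is odd, $\psi'\in L^2$.

Lemma 3 gives $\psi=0$ in the last two cases as well. Hence $q=0$ and $c=0$, where at $\mu=0$ we use $\hat{\mathsf a}(0)=1$. By the Fredholm alternative, $1+\hat{\mathcal K}$ is invertible.

*Step 3: decay.* The operator-valued Paley–Wiener theorem [16, Chapter 0] states that if $\mathcal K\in L^1(\mathbb R_+)$ and $1+\hat{\mathcal K}$ is invertible on $\operatorname{Re}\mu\ge0$, then its inverse is $1+\hat{\mathcal R}$ with $\mathcal R\in L^1(\mathbb R_+)$. Differentiating in $\mu$ gives

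$$t\mathcal R=-(\delta_0+\mathcal R)*(t\mathcal K)*(\delta_0+\mathcal R).$$

This yields first $\mathcal R=O(\langle t\rangle^{-1})$, and then $\mathcal R=O(\langle t\rangle^{-\gamma'})$. Convolutions of decaying functions decay. ∎

The next lemma removes the term $T_2\bar\rho$. As a result, the random phase of the soliton will not enter the linear evolution.

**Lemma 5.** *There are $\mathcal V,\mathcal B\in\mathfrak A$, with $\mathcal B=o(1)$, such that $H=\frac12p^2+\mathcal V$ and $\Gamma\rho=\rho+\mathcal B\bar\rho$ satisfy:*

1. $\|e^{-itH}\|_{X\to Y}\lesssim\langle t\rangle^{-\gamma'}$ *for $t\ge0$.*
2. $\Gamma\Pi e^{s\mathcal L}\rho=e^{-is(H+\omega)}\Gamma\rho$ *for $\rho\in PY$.*
3. *The operator $p^2\mathcal B+\mathcal Bp^2$ is bounded from $Y$ to $X$. For $\varpi$ near $(1,0,1)$, $\|\Gamma\mathcal T_\varpi-\mathcal T_\varpi\Gamma\|_{Y\to X}\lesssim|\varpi-(1,0,1)|$.*

*Proof.* Let $J=H_*+\omega$. We claim that $T\mapsto\int_0^\infty e^{-tJ}Te^{-tJ}dt$, which inverts $\mathcal B\mapsto J\mathcal B+\mathcal BJ$, is bounded on $\mathfrak A$. With $\mathsf E=e^{-tp^2/2}$, Duhamel's formula gives

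$$e^{-tH_*}=\mathsf E-\mathsf E*\mathcal V_*\mathsf E+\mathsf E*\mathcal V_*e^{-tH_*}*\mathcal V_*\mathsf E .$$

The heat semigroup grows at most polynomially on $X$ and $Y$. Since $H_*\ge0$, the middle factor maps $L^2\to H^1$ with norm $O(1+t^{-1/2})$. After conjugation by $D_\lambda$, the Lipschitz constants in $\lambda$ obey the same bounds up to polynomial factors, because $D_\lambda\mathcal V_*D_\lambda^{-1}$ is also Lipschitz as an operator on $L^2$. The factor $e^{-2\omega t}$ proves the claim.

By contraction we can therefore solve

$$J\mathcal B+\mathcal BJ=T_2-T_1\mathcal B-\mathcal B\bar T_1+\mathcal B\bar T_2\mathcal B,\qquad\mathcal B=P\mathcal BP=o(1).$$

Put $H=H_0+T_1-\mathcal B\bar T_2$. Differentiating $\Gamma\rho$ along (4.4) gives (2). Lemma 4 and a Neumann series give (1).

The equation for $\mathcal B$ gives the first part of (3). That part implies the commutator bound for $S(-a)$. The bound for $D_\lambda$ holds because $\mathcal B\in\mathfrak A$, and the bound for scalars is immediate. ∎

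## 5. The drift of the soliton parameters

By the implicit function theorem, every $v$ close in $Y+L^2$ to $\{g_s:0\le s\le2\}$ has a locally unique decomposition

$$v=\mathcal T_\varpi(g+\rho),\qquad P\rho=\rho,$$

with $\varpi$ smooth in $v$. Put $G=\mathcal T_\varpi g$, $r=v-G$ and $m=|\zeta|^2/\lambda$. Define

$$\mathfrak m=\|G\|_2^2+2\operatorname{Re}\langle G,r\rangle,\qquad\mathfrak q=Q(G)+Q'(G)r+\tfrac12Q''(G)[r,r],$$

$$\Phi=(\Phi_m,\Phi_\lambda)=\Big(\log\mathfrak m,\ \frac{\log\mathfrak q-(\sigma+1)\log\mathfrak m}{\sigma-2}\Big).$$

The map $\varpi\mapsto G\in\Sigma^3$ is $C^2$. By (4.1) and (4.2), $\Phi$ is therefore $C^2$ on this neighbourhood in $Y+L^2$. By scaling,

$$\Phi(v)=(\log m,\log\lambda)+\Phi(g+\rho).\tag{5.1}$$

The drift of $\Phi$ will turn out to be

$$\mathcal A\Phi=-\iint|b-c|\,\mathcal X_c\mathcal X_b\Phi(g)\,db\,dc .$$

This is continuous in $\sigma$, by dominated convergence.

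**Lemma 6.** *At $\sigma=4$ we have $\mathcal A\Phi=(-\mathsf c_m,\mathsf c_\lambda)$, with $\mathsf c_\lambda>10\,\mathsf c_m>0$.*

*Proof.* At $\phi_0$ we have $M=1$, $K=\frac12$ and $Q=\frac18$. Up to constants and terms of third order in $\rho$,

$$\Phi_m=\log M-\|\rho\|_2^2,\qquad2\Phi_\lambda=\log\frac KM+\|\rho\|_2^2-2\|p\rho\|_2^2+4\langle\rho,W\rho\rangle .$$

By scaling it suffices to check this at $v=\phi_0+\rho$, where it is immediate. Note that $\mathcal X_bM=0$.

Write $f_n(b)=\int\tilde f_n(\Omega)e^{ib\Omega}d\Omega$. For a real symmetric operator $T$, Plancherel's theorem gives

$$\mathcal A\langle\rho,T\rho\rangle=8\pi\sum_{m,n\ge2}T_{mn}\int\tilde f_m\tilde f_n\,\frac{d\Omega}{\Omega^2}.$$

This is nonnegative if $T\ge0$. Using (2.1), $V_b(\phi_0)=f_0(b)/10$ and an integration by parts, we also get

$$\mathcal A\log K=32\pi\sum_{n\ge1}\mathrm{p.v.}\!\int\tilde f_n^2\,\frac{d\Omega}\Omega-128\int V_b^2\,db .$$

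The subtracted term equals $\frac25\pi c_0^2$.

From (3.3), $8\tilde f_1/c_1$ equals $(2\Omega^2+2\Omega+1)e^{-\Omega}$ for $\Omega>0$, and $e^{\Omega}$ for $\Omega<0$. So $n=1$ contributes $\frac{15}4\pi c_1^2=\frac65\pi c_0^2$. For $n\ge2$,

$$\tilde f_n=(-1)^nc_n\frac{(n-2)!}{(n+1)!}\,\Omega^3L^{(3)}_{n-2}(2\Omega)\,e^{-\Omega}\,1_{\Omega>0}.$$

Orthogonality and the recurrence of the Laguerre polynomials give

$$\int\frac{\tilde f_n^2}\Omega=\frac{c_n^2(3n^2-2)}{32n(n^2-1)},\qquad\int\frac{\tilde f_n^2}{\Omega^2}=\frac{c_n^2}{16(n^2-1)},\qquad\int\frac{\tilde f_n\tilde f_{n+1}}{\Omega^2}=\frac{c_nc_{n+1}}{32n(n+1)}.$$

We have $(p^2)_{nn}=2n+\frac12$ and $(p^2)_{n,n+1}c_{n+1}=\frac45(n+\frac12)c_n$. Dropping the nonnegative contribution of $W$,

$$2\mathsf c_\lambda\ge\tfrac45\pi c_0^2+\pi\sum_{n\ge2}c_n^2\,\frac{(n+4)(n-2)}{5n(n^2-1)}\ge0.8\,\pi c_0^2 .$$

On the other hand, $c_{n+1}^2\le0.64\,c_n^2$, so

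$$0<2\mathsf c_m=\pi\sum_{n\ge2}\frac{c_n^2}{n^2-1}\le\pi c_0^2\Big(\frac{0.1536}3+\frac{0.08192}{8\cdot0.36}\Big)<0.08\,\pi c_0^2 .\qquad∎$$

## 6. One step of the dynamics

Substitute $v=\mathcal T_\varpi\tilde v$, $\tau=\lambda^4t$ and $\beta=\lambda^2(B-a)$ in (1.2). Then $\tilde v$ solves

$$\partial_\tau v=\epsilon\,\mathcal X_{\beta_\tau}(v),\qquad\epsilon=|\zeta|^{2\sigma}\lambda^{-4}=m^\sigma\lambda^{\sigma-4}.\tag{6.1}$$

We follow (6.1) for one unit of averaged time. Put

$$A=\epsilon^{1/2-\delta},\qquad\|\rho\|_*=\sup_z\frac{|\rho^\sharp(z)|}{\min(\langle z\rangle,\epsilon^{-1})^{0.01}}.$$

Note that $\|\rho\|_Y\lesssim\|\rho\|_*\le\|\rho\|_Z$.

**Proposition 7.** *Let $\beta_0=0$ and $v_0=g+\rho+h\in H^1$. Assume $P\rho=\rho$, $\|\rho\|_*\le A$, $\|h\|_{H^1}\le\epsilon^3$ and $\|v_0\|_2^2\le\epsilon^{-0.26}$. There are a stopping time $\tau_+$ and $\mathcal F_{\tau_+}$-measurable variables $\xi\in X$, $\mathsf M\in\mathbb R^2$ and $\nu,j\ge0$ such that, for all $q<\infty$,*

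$$\begin{gathered}\mathbb E\xi=0,\qquad\mathbb E\mathsf M=0,\qquad\|\xi\|_X+\|H\xi\|_X\lesssim\nu,\\ \|\nu\|_{L^q}+\|\mathsf M\|_{L^q}\lesssim_q\epsilon^{1/2},\qquad\mathbb Ej^{0.66}\lesssim\epsilon^{1.009}.\end{gathered}\tag{6.2}$$

*With probability $1-O(\epsilon^{1.009})$ the step succeeds, in the following sense. The solution exists up to $\tau_+\le\epsilon^{-4.04}j$. We have $v_{\tau_+}=\mathcal T_{\varpi_+}(g+\rho_+)$, with $P\rho_+=\rho_+$, $\varpi_+=(e^{i\omega},1,1)+O(A)$ and $\beta_{\tau_+}=a_+$. Moreover,*

$$\zeta_+D_{\lambda_+}\Gamma\rho_+=e^{-ia_+H}(\Gamma\rho+\xi+\mathsf e+d),\qquad\|\mathsf e\|_X\le\epsilon^{1-3\delta},\quad\|d\|_Z\le\epsilon j,\tag{6.3}$$

$$\Phi(v_{\tau_+})-\Phi(v_0)=\epsilon(-\mathsf c_m,\mathsf c_\lambda)+\mathsf M+o(1)(\epsilon+\nu^2+\|\rho\|_Y^2)+O(\epsilon^{0.6}j).\tag{6.4}$$

*Proof.* **Step 1: local times.** Let $L^b_\tau$ be the local time of $\beta$, and put $s=\epsilon L^0_\tau$. Let $\tau_s$ be the inverse of this clock, and let $\hat\tau$ be the first visit to $2$ after $\tau_1$.

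Let $\tau^*$ be the first time at which $\|v-g_s\|_*=C_0A$ or $s=2$, where $C_0$ is a large constant. Let $\tau_+$ be the first time $\tau\ge\tau_1$ at which $\beta_\tau=a(v_\tau)$ or $\tau\ge\tau^*\wedge\hat\tau$. Put $R=\epsilon^{-0.96}$ and $\mathcal D=\{|z|\le R\}$.

The Ray–Knight theorems give $\mathbb E\,\epsilon L^b_{\tau_s}=s$ and $\|L^b_{\hat\tau}-L^b_{\tau_1}\|_{L^q}\lesssim\langle b\rangle$. They also give $\|\epsilon L^b_{\hat\tau}\|_{L^q}\lesssim1$ for $|b|\le R$. Tanaka's formula and the Burkholder–Davis–Gundy (BDG) inequality then give

$$\Big\|\sup_{\tau\le\hat\tau}\epsilon|L^b_\tau-L^c_\tau|\Big\|_{L^q}\lesssim(\epsilon|b-c|)^{1/2}\qquad(|b|,|c|\le R).$$

Put $\mathcal J_\tau=\tau^{3/4}+\sup_c\int_0^\tau|\beta-c|^{-1/2}$, and define

$$\nu=\int_{|b|\le R}\langle b\rangle^{-\sigma}\sup_{\tau\le\tau_+}|\epsilon L^b_\tau-s|\,db,\qquad j=\epsilon^{1.53}+\epsilon^{3.03}\mathcal J_{\tau_+}.$$

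The variable $\mathcal J_T$ has the law of $T^{3/4}\mathcal J_1$, and $\mathcal J_1$ has all moments. Also $\mathbb P(\epsilon^2\hat\tau>T)\lesssim T^{-1/2}$. So $\epsilon^{3/2}\mathcal J_{\hat\tau}$ has bounded moments of every order below $2/3$. This proves the bounds on $\nu$ and $j$.

Using also Kolmogorov's criterion, we may restrict to the event on which

$$\begin{gathered}j\le1,\qquad\nu\le\epsilon^{1/2-\eta},\qquad\sup_{|b|\le R,\ \tau\le\hat\tau}|\epsilon L^b_\tau-s|\le\epsilon^{0.01},\\ L^0_{\hat\tau}-L^0_{\tau_1}+\int\langle b\rangle^{-\sigma}(L^b_{\hat\tau}-L^b_{\tau_1})\,db\le\epsilon^{-\eta}.\end{gathered}\tag{6.5}$$

On this event $\tau_+\le\epsilon^{-4.04}j$.

Let $\mathcal G(b,c)=|b|+|c|-|b-c|$, which lies in $[0,2|b|]$. For a continuous adapted process $\Theta$ of finite variation, Tanaka's formula gives

$$\int_0^\tau\Theta\,(dL^b-dL^0)=\int_0^\tau\Theta\,\partial_c\mathcal G(b,\beta)\,d\beta-\Theta_\tau\mathcal G(b,\beta_\tau)+\int_0^\tau\mathcal G(b,\beta)\,d\Theta.\tag{6.6}$$

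**Step 2: an a priori bound.** Before $\tau^*$, we have $|v^\sharp|\lesssim\langle z\rangle^{-1/2}$ on $\mathcal D$ and $|v^\sharp|\lesssim\epsilon^{0.48}$ outside $\mathcal D$. By the mass bound, $1_{\mathcal D^c}f(v^\sharp)$ is $O(\epsilon^{3.09})$ in $L^1_x$ and $O(\epsilon^{3.7})$ in $L^2_x$.

Let $d_\tau$ be $h$ plus the contribution of this exterior part to $v_\tau$. Then $\|d_\tau\|_Z\lesssim\epsilon^{1.06}j$, and the total variation of $d$ in $L^2$ is $O(\epsilon^{0.66}j)$.

Put $y=v-g_s$, $\Theta=1_{\mathcal D}(f(v^\sharp)-f(g_s^\sharp))$ and

$$n_\tau=i\int_{|b|\le R}\int_0^\tau F_b(g_s)\,(\epsilon\,dL^b-ds)\,db .$$

Integration by parts in time gives $\|n_\tau\|_{\Sigma^5}\lesssim\nu$. Also $\mathbb En_{\tau_s}=0$. The occupation formula gives

$$y_\tau=\rho+i\mathcal E\Big(\int_0^\tau\Theta\,\epsilon\,dL^b\Big)+n_\tau+d_\tau+O_X(\epsilon^{1.2}),\tag{6.7}$$

where the last term comes from $f(g_s^\sharp)$ outside $\mathcal D$.

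We have $|\Theta|\lesssim\langle z\rangle^{0.01-\sigma}\|y\|_*$. By (4.2) and (6.5), an interval on which $s$ increases by $\vartheta$ contributes $O(\vartheta+\epsilon^{0.01})\sup\|y\|_*$ to the integral term in $X$. A bounded number of such intervals gives $\|y\|_*\lesssim A$, with a constant independent of $C_0$. So $\tau^*>\tau_+$.

After $\tau_1$ we have $a(v)=1+O(A)$. Hence $\beta$ meets $a(v)$ before $\hat\tau$.

**Step 3: proof of (6.3).** By the dispersive estimate and (6.5), $v^\sharp_\tau(z)$ has total variation $O(1)$ in $\tau$. So $\Theta$ has total variation $O(\langle z\rangle^{-\sigma})$.

Apply (6.6), multiplied by $\epsilon$. Its last two terms are $O(\epsilon\langle z\rangle^{1-\sigma})$. The supremum of the stochastic integral, stopped at $\tau^*\wedge\tau_+$, has $L^q$ norm $O(\epsilon^{1/2}A\langle z\rangle^{0.51-\sigma})$. By Minkowski's inequality and (4.2), we may therefore replace $\epsilon\,dL^b$ by $ds$ in (6.7). The error is $O_X(A^2)$, outside an event of probability $O(\epsilon^2)$.

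Taylor expansion of $\Theta$ then gives

$$y_\tau=\rho+\int_0^\tau i\bar F'(g_s)y\,ds+n_\tau+d_\tau+O_X(A^2).$$

Solve this linear equation by Duhamel's formula. We obtain

$$\|y_\tau\|_Y\lesssim\|\rho\|_Y+\nu+A^2.\tag{6.8}$$

By (6.5), $s$ and $n$ change by $O(\epsilon^{1-\eta})$ after $\tau_1$. Hence

$$v_{\tau_+}=e^{i\omega}S(-1)\big(g+e^{\mathcal L}\rho+\xi'+O_X(A^2)\big)+d_{\tau_+}.$$

Here $\xi'$ is a deterministic linear function of $(n_{\tau_s})_{s\le1}$. So $\mathbb E\xi'=0$ and $\|\xi'\|_{\Sigma^5}\lesssim\nu$.

Write $\mathcal T_{\varpi_+}=e^{i\omega}S(-1)\mathcal T'$. The parameters of $\mathcal T'$ are within $O(A)$ of $(1,0,1)$. Thus $\mathcal T'g-g\in\mathsf T+O_X(A^2)$ and $P^\perp\mathcal T'\rho_+=O(A^2)$. Applying $\Pi$,

$$\mathcal T'\rho_+=\Pi e^{\mathcal L}\rho+\Pi\xi'+O_X(A^2)+O_Z(\epsilon^{1.06}j).$$

Now apply $\Gamma$ and use Lemma 5. Then replace $S(a_+-1)$ by $e^{-i(a_+-1)H}$, at a cost $O_X(A^2)$. This gives (6.3) with $\xi=e^{i(H+\omega)}\Gamma\Pi\xi'$. The bound on $H\xi$ follows from Lemma 5(3).

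**Step 4: the averaged flow almost conserves $\Phi$.** Let $\mathcal X_b^{\mathcal D}(v)=iS(-b)[1_{\mathcal D}f(v^\sharp)(b,\cdot)]$ and $\mathsf h=\int\mathcal X_b^{\mathcal D}(v)\,db$. Write $v=G+r$ as in Section 5, so that $\|r\|_*\lesssim A$. By (4.2),

$$-i\mathsf h=\bar F(G)+\bar F'(G)r+\tfrac12\bar F''(G)[r,r]+O_X(\epsilon^{1.2}).$$

Put $\dot G=DG(v)\mathsf h$. Then $\dot G=\mathsf h+O_X(A)$, and therefore

$$\begin{aligned}D\mathfrak q[\mathsf h]&=Q'(G)\mathsf h+Q''(G)[r,\mathsf h]+\tfrac12Q'''(G)[r,r,\dot G]\\&=\operatorname{Re}\langle-i\mathsf h,\mathsf h\rangle+O(\epsilon^{1.2})=O(\epsilon^{1.2}).\end{aligned}$$

Since $\operatorname{Re}\langle v,\mathsf h\rangle=0$, we have $D\mathfrak m[\mathsf h]=-2\operatorname{Re}\langle r,\mathsf h-\dot G\rangle$. By scaling, take $G=g$, and put $\mathsf L=i(\frac12p^2+\omega)$. Then $\mathsf h=\mathsf Lv+\mathcal Lr+O_X(A^2)$. Also $DG(v)\mathsf Lv=\mathsf Lg$ by symmetry, and $DG(g)=1-\Pi$. So (4.4) gives

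$$\mathsf h-\dot G=-i(\mathcal V_*+T_1)r-iT_2\bar r+O_X(A^2).$$

As $\mathcal V_*$ is symmetric,

$$|D\Phi[\mathsf h]|\le o(1)\|r\|_Y^2+O(\epsilon^{1.2}).\tag{6.9}$$

The same calculation without the cutoff shows that $\int\mathcal X_b\Phi\,db$ and its first derivative vanish at each $g_s$.

**Step 5: proof of (6.4).** Put $\Theta^b=\mathcal X_b^{\mathcal D}\Phi(v_\tau)$, which is $O(\langle b\rangle^{-\sigma})$. The increment of $\Phi$ is

$$\iint\Theta^b\,\epsilon\,dL^b\,db+O(\epsilon^{0.6}j).$$

Apply (6.6). The $dL^0$ term is controlled by (6.8) and (6.9). The stochastic integral, stopped at $\tau^*\wedge\tau_+$, defines $\mathsf M$. Its integrand is $O(\epsilon\langle\beta\rangle^{1-\sigma})1_{|\beta|\le R}$, so (6.2) holds.

Up to $O(\epsilon^{0.6}j)$, the two remaining terms are

$$\epsilon\iint\mathcal G(b,c)\int_0^{\tau_+}\mathcal X^{\mathcal D}_c\mathcal X^{\mathcal D}_b\Phi(v_\tau)\,\epsilon\,dL^c\,db\,dc-\epsilon\int\mathcal G(b,a_+)\,\Theta^b_{\tau_+}\,db .$$

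The second derivative here is $O(\langle b\rangle^{-\sigma}\langle c\rangle^{-\sigma})$. By (6.5) and continuity, this expression equals $o(\epsilon)$ plus $\epsilon$ times

$$\int_0^1\!\!\iint\big(|b|+|c|-|b-c|\big)\mathcal X_c\mathcal X_b\Phi(g_s)\,db\,dc\,ds-\int\big(|b|-|b-1|\big)\mathcal X_b\Phi(g_1)\,db .$$

The $|c|$ term vanishes by Step 4. The $|b|$ term equals $\int|b|\,[\mathcal X_b\Phi(g_1)-\mathcal X_b\Phi(g_0)]\,db$. It cancels the last integral, because $\mathcal X_b\Phi(g_s)=\mathcal X_{b-s}\Phi(g)$. What remains is $\mathcal A\Phi$, and Lemma 6 applies. ∎

## 7. Proof of Theorem 1

By scaling, assume $\lambda_0=1$. Start from $\varpi_0=(\zeta,0,1)$ and $\rho_0=0$. Apply Proposition 7 repeatedly, using (6.1) and the strong Markov property, with $h=0$ after the first step. This gives stopping times $t_n$ with

$$v(t_n)=\mathcal T_{\varpi_n}(g+\rho_n),\qquad B_{t_n}=a_n\qquad(n\ge1).$$

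The centres satisfy $a_{n+1}-a_n=\lambda_n^{-2}(1+o(1))$. Put

$$\mathsf t_n=\sum_{k<n}\epsilon_k,\qquad\bar\epsilon_n=\epsilon_0e^{-4\mathsf c_m\mathsf t_n},\qquad N_n=\epsilon_n^{-1+6\delta}.$$

We perform step $n$ only if all earlier steps succeeded and the following bounds hold up to index $n$:

- **(I1)** $|\log\lambda_n-\mathsf c_\lambda\mathsf t_n|+|\log(m_n/m_0)+\mathsf c_m\mathsf t_n|\le\eta\log(1/\bar\epsilon_n)$.
- **(I2)** $|\log(\lambda_n/\lambda_k)|+|\log(m_n/m_k)|\le\epsilon_k^{1/2-2\delta}\sqrt{n-k}$ whenever $0\le n-k\le10N_k$.
- **(I3)** $\|\rho_n\|_*\le\epsilon_n^{1/2-\delta}$.

The variables of unperformed steps are set to zero. We show that all steps are performed, with probability tending to one as $\epsilon_0\to0$.

### 7.1. Consequences of (I1) and (I2)

Write $\lessapprox$ for an inequality up to a factor $\epsilon_n^{-C\eta}$. Up to such factors, (I1) says that $\epsilon_n$ equals $\bar\epsilon_n$, and that $|\zeta_n|\epsilon_n$ equals $\zeta_0\epsilon_0e^{(\mathsf c_\lambda-9\mathsf c_m)\mathsf t_n/2}$. The latter increases, by Lemma 6. Hence, for $k\le n$,

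$$|\zeta_k|\epsilon_k\lessapprox|\zeta_n|\epsilon_n,\qquad\epsilon_n\lessapprox\epsilon_k,\qquad\lambda_k\lessapprox\lambda_n\le\epsilon_n^{-C},\qquad\mathsf t_n\lessapprox1.\tag{7.1}$$

Also $m_0/m_n\lessapprox\epsilon_n^{-1/4}$, which gives the mass hypothesis of Proposition 7.

Group the indices $k$ according to the integer part of $\mathsf t_k$. This gives $a_n\le\epsilon_0^{-2}$ and, for $c>0$ and $0\le\alpha\le1$,

$$\sum_k\epsilon_k^{1+c}\lesssim_c\epsilon_0^{c/2},\qquad\sup_b\sum_{k\le n}\epsilon_k^{1-\alpha}\langle\lambda_k^2(b-a_k)\rangle^{-\alpha}\lessapprox1.\tag{7.2}$$

By (I2), the quantities $\lambda_k,|\zeta_k|,\epsilon_k$ are within a factor $1+o(1)$ of $\lambda_n,|\zeta_n|,\epsilon_n$ when $0\le n-k\le3N_n$.

### 7.2. The probabilistic estimates

With probability tending to one, every performed step succeeds and

$$\sum_kj_k\le1,\qquad\nu_k\le\epsilon_k^{1/2-\eta},\qquad\sum_{k<n}\nu_k^2\lesssim1+\mathsf t_n,\tag{7.3}$$

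$$\Big|\sum_{k<n}\mathsf M_k\Big|\le\frac\eta{10}\log\frac1{\bar\epsilon_n},\qquad\Big|\sum_{k\le l<n}\mathsf M_l\Big|\le\epsilon_k^{1/2-\delta}\sqrt{n-k}\quad(n-k\le10N_k).\tag{7.4}$$

Success of the steps and the first two bounds follow by summing the conditional estimates (6.2) with (7.2). For the third bound, the compensated sum is a martingale of total variance $O(\epsilon_0^{1/2})$.

For the fourth, use Doob's inequality on dyadic ranges of $\mathsf t_n$. The failure probability is $O\big(\sum_i2^i(2^i+|\log\epsilon_0|)^{-2}\big)$, which tends to zero. For the fifth, BDG shows that each inequality fails with conditional probability $O(\epsilon_k^3)$.

We also need cancellation between the waves emitted at different steps. Let $s_k(a)$ be the point of $[0,2N_k]$ nearest to $\lambda_k^2(a-a_k)$, and put

$$\Xi_l(a)=\sum_{k<l}\mathcal T_{\varpi_k}S(-s_k(a))\,e^{-is_k(a)H}\xi_k .$$

For fixed $a$, this is a martingale in $l$. We claim that, with probability tending to one, for every performed step $n$,

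$$\max_{l\le n+1}\ \sup_{0\le a\le2\epsilon_0^{-2}}\|\Xi_l(a)\|_Z\lessapprox|\zeta_n|\epsilon_n^{1/2}.\tag{7.5}$$

To prove it, write

$$S(-s)e^{-isH}\xi=\xi-i\int_0^sS(-t)\mathcal Ve^{-itH}\xi\,dt .$$

By (4.1) and Lemma 5(1), the free evolution of this function is $O(\nu\langle b\rangle^{-1/2})$, and its $L^2$ norm is $O(\nu)$. Applying the same identity to $H\xi$ bounds its $H^2$ norm by $O(\nu)$. It is also Lipschitz in $s$ with values in $L^2$.

Fix a unit range of $\mathsf t_n$. On it, $\epsilon_n$ and $|\zeta_n|$ are deterministic up to the allowed factors. Take $q=1/\eta$ and fix $(a,b)$. BDG, Minkowski's inequality, (6.2), (7.1) and (7.2) give

$$\big\|\max_l|\Xi_l(a)^\sharp(b,\cdot)|\big\|_{L^q(\mathbb P\otimes dx)}\lessapprox|\zeta_n|\epsilon_n^{1/2}.$$

Apply Chebyshev's inequality on a net of $\epsilon_n^{-C}$ points $(a,b)$ with $|b|\le\epsilon_n^{-C}$. This costs a factor $\epsilon_n^{-C\eta}$, and the failure probabilities are summable over the ranges.

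On (7.3), the $H^2$ norms and Lipschitz constants of $\Xi_l$ are at most $\epsilon_n^{-C}$. Interpolation therefore passes from $L^q_x$ to $L^\infty_x$, and from the net to all points. For larger $|b|$, the pointwise decay of the summands suffices. This proves (7.5).

The rest of the argument is deterministic. Assume (7.3)–(7.5), and suppose that steps $0,\dots,n$ were performed. We prove (I1)–(I3) at index $n+1$.

### 7.3. The radiation near the soliton

Put $H_\lambda=\lambda^2D_\lambda HD_\lambda^{-1}=\frac12p^2+\mathcal V_\lambda$. By (7.1) and (7.3), the sum

$$\Delta_n=\sum_{k<n}S(a_n-a_k)\,\zeta_kD_{\lambda_k}d_k$$

satisfies $\|\Delta_n\|_Z\lessapprox|\zeta_n|\epsilon_n$. Its interaction with $\mathcal V$ can be absorbed into $\mathsf e_n$. Thus (6.3) gives

$$\zeta_kD_{\lambda_k}\Gamma\rho_k=\Psi(a_k)+\Delta_k\qquad(k\le n+1).$$

Here $\Psi(0)=0$, and $i\partial_a\Psi=H_{\lambda_k}\Psi$ on $(a_k,a_{k+1}]$. Just after $a_k$, the function $\Psi$ jumps by $\zeta_kD_{\lambda_k}(\xi_k+\mathsf e_k)$, with $\|\mathsf e_k\|_X\lesssim\epsilon_k^{1-3\delta}$.

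Put $\Psi^k(a)=e^{-i(a-a_k)H_{\lambda_k}}\zeta_kD_{\lambda_k}\xi_k$. We claim that for $a\in(a_n,a_{n+1}]$,

$$\Psi(a)=\sum_{n-N_n\le k\le n}\Psi^k(a)+\zeta_nD_{\lambda_n}O_Y(\epsilon_n^{1-C\delta}).\tag{7.6}$$

Use Duhamel's formula from time $0$ with the fixed operator $H_{\lambda_n}$, and apply $(\zeta_nD_{\lambda_n})^{-1}$. The sources in step $k$ are the jump and $(\mathcal V_{\lambda_k}-\mathcal V_{\lambda_n})\Psi$.

Suppose first that $k<n-N_n$, and put $L=\lambda_n/\lambda_k$. By (I3) and (4.3), these sources have total $X$ norm $\lessapprox L^{2\gamma}|\zeta_k/\zeta_n|\epsilon_k^{1/2-\delta}$. By (I2), the elapsed time is $\gtrsim L^2N_k$. Lemma 5(1) and (7.1) bound their total contribution by

$$\epsilon_n^{-C\delta}\sum_k|\zeta_k/\zeta_n|\,\epsilon_k^2\le\epsilon_n^{1-C\delta}.$$

Suppose next that $l=n-k\le N_n$. Since $\mathcal V\in\mathfrak A$, (I2) shows that the two potentials differ by $O(\epsilon_n^{1/2-2\delta}\sqrt l)$. These terms and the $\mathsf e_k$ contribute

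$$\lesssim\epsilon_n^{1-3\delta}\sum_{l\le N_n}\langle l\rangle^{1/2-\gamma'}\le\epsilon_n^{1-C\delta}.$$

The same bound covers replacing $H_{\lambda_n}$ by $H_{\lambda_k}$ in the evolution of $\xi_k$. This proves (7.6).

In particular, with a constant independent of $\epsilon_0$ and $\sigma$,

$$\|\rho_{n+1}\|_Y\lesssim\sum_{n-N_n\le k\le n}\langle n-k\rangle^{-\gamma'}\nu_k+\epsilon_n^{0.9}.\tag{7.7}$$

### 7.4. Closing the induction

By (7.7) at the earlier indices, Young's inequality and (7.3),

$$\sum_{k\le n}\|\rho_k\|_Y^2\lesssim1+\mathsf t_n .$$

Sum (6.4) over steps $0,\dots,n$, using (5.1) and (7.4). The errors other than the martingale total $o(1)(1+\mathsf t_{n+1})$. This gives (I1).

Sum instead over the last $l$ steps, starting at $k$, where $l\le10N_k$. The parameters change by $O(\epsilon_k^{1/2-\delta}\sqrt l+l\epsilon_k^{1-2\delta})$. This gives (I2).

For (I3), compare $S(-a)\Psi(a)$ with $\Xi_{l+1}(a)$ on each interval $(a_l,a_{l+1}]$ with $l\le n$. Their difference jumps by $\mathcal T_{\varpi_l}\mathsf e_l$. Its derivative is

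$$-iS(-a)\Big[\mathcal V_{\lambda_l}\Psi-\sum_{k:\ 0<s_k(a)<2N_k}\mathcal V_{\lambda_k}\Psi^k\Big].$$

The sum includes all $k$ with $0\le l-k\le N_l$, and none with $l-k>3N_l$. By (7.6), (I2) and Lemma 5(1), the difference changes by $\mathcal T_{\varpi_l}O_X(\epsilon_l^{1-C\delta})$ during step $l$. Summing with (4.1), (7.1) and (7.2) for $\alpha=\frac12$, we get

$$\|\Gamma\rho_{n+1}\|_Z\le\epsilon_n^{1/2-C\delta}.\tag{7.8}$$

Moreover, the sum in (7.6) is $S(a)$ applied to a difference of two of the $\Xi_l(a)$. So (7.5) gives

$$\Gamma\rho_{n+1}=O_Z(\epsilon_n^{1/2-C\eta})+O_Y(\epsilon_n^{1-C\delta}).\tag{7.9}$$

Use (7.9) where $\langle z\rangle\le\epsilon_n^{-1/4}$, and (7.8) elsewhere. If $C\delta<1/400$, this gives $\|\Gamma\rho_{n+1}\|_*\le\epsilon_n^{1/2-C\eta}$. By (7.7), $\rho_{n+1}-\Gamma\rho_{n+1}=O_X(\epsilon_n^{1/2-\eta})$. Since $C\eta=C\delta^2<\delta$, (I3) follows.

### 7.5. Blow-up

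All steps are therefore performed. We have $\mathsf t_n\to\infty$, since otherwise (I1) would bound $\epsilon_n$ from below. By Proposition 7, (I1), (7.3) and Lemma 6,

$$\sup_nt_n\le\sum_n\lambda_n^{-4}\epsilon_n^{-4.04}j_n\le\epsilon_0^{-5}\sup_ne^{(20\mathsf c_m-4\mathsf c_\lambda)\mathsf t_n}=\epsilon_0^{-5}.$$

Since $B_{t_n}=a_n$, we have $u(t_n)=\zeta_nD_{\lambda_n}(g+\rho_n)$. Hence $|u(t_n,0)|\gtrsim|\zeta_n|\to\infty$, and $T^*\le\epsilon_0^{-5}$. ∎
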